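\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\bM}{\mathbf M}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\com}{\operatorname{com}}

\title{\bfseries Square-Root Soundness for Almost Satisfiable\\ Linear Equations of Bounded Arity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A random assignment satisfies, on average, half of a system of $m$ linear
equations modulo $2$. For equations of bounded arity, H{\aa}stad and
Venkatesh approximated the best advantage over one half within a factor
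$O(\sqrt m)$, while their lower bound was smaller than every power of $m$.
We show that the exponent $1/2$ is optimal, even on almost satisfiable
systems. Unless NP has randomized subexponential-time algorithms, for every
$\gamma>0$ there is a constant arity $k$ for which no polynomial-time
algorithm distinguishes the values
\[
 1-o(1)\qquad\text{and}\qquad \tfrac12+m^{-1/2+\gamma}.
\]

The proof constructs an encoding of length $2^{O(\lambda)}$ for messages of
any length polynomial in $\lambda$. A linear claim about the message can be
verified with a constant number of queries, affine checks, and list-decoding
error $2^{-\Omega(\lambda)}$. Its core is a test for low-order difference
operators that is sound in the rank metric. Our reduction is randomized and
takes subexponential time. We do not prove NP-hardness.
\end{abstract}

\section{Introduction}

\paragraph{Why a polynomially small advantage is hard to reach.}
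An instance of Max-$k$-Lin is a list of $m$ linear equations modulo $2$, each
in exactly $k$ variables. Gaussian elimination decides whether all of them
can be satisfied. H{\aa}stad~\cite{Has01} proved that, for $k\ge3$ and
constant $\delta>0$, it is NP-hard to distinguish value $1-\delta$ from value
$\frac12+\delta$. H{\aa}stad and Venkatesh~\cite{HV04} then asked how well
the advantage over $\frac12$ can be approximated as a function of $m$. For
every fixed $k$ they achieved the ratio $O(\sqrt m)$. Their lower bound for
fixed $k$ was $2^{(\log m)^{1-\delta}}$, and they reached polynomial factors
only by letting the arity grow.

The gap reflects a general obstacle. Reductions of this kind start from a
constant-query PCP and inherit its soundness error, and the standard
constructions do not make that error polynomially small in the proof length
$N$. Extra running time does not remove the obstacle by itself. Even with an
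almost exponential blow-up, parallel repetition gives error
$N^{-1/\Theta(\log\log N)}$~\cite{DHK15}.

\paragraph{Square-root soundness: the main result.}
For all $\varepsilon,\gamma>0$ we give a constant $k$ and a randomized
reduction from 3SAT to Max-$k$-Lin that runs in time $2^{O(n^\varepsilon)}$
and produces the gap
\[
 \boxed{\ 1-o(1)\quad\text{versus}\quad \tfrac12+m^{-1/2+\gamma}.\ }
\]
Gaussian elimination prevents completeness $1$, and the algorithm
of~\cite{HV04} prevents an exponent below $-1/2$. Thus, if NP has no
randomized subexponential-time algorithms, the optimal approximation exponent
for the advantage in Max-$k$-Lin tends to $1/2$ as the constant $k$ grows.

\paragraph{The mechanism: small probabilities become small ranks.}
The table of a binary matrix of order $\lambda$ has $2^\lambda$ entries and
carries $\lambda^2$ bits. By the polynomial Freiman--Ruzsa theorem, the
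linearity test on such a table remains meaningful at acceptance probability
$2^{-\eta\lambda}$, for a small constant $\eta$. A matrix identity that holds
on a random vector with this probability holds up to an error of rank
$\eta\lambda$. We therefore look for a constant number of matrix identities
that remain sound under errors of linear rank, and whose solutions carry many
more than $\lambda$ bits. Low-order difference operators provide them.

\paragraph{Linear commitments: the underlying structural theorem.}
The outcome is an unconditional coding theorem. A vector of polynomial length
over a field of size $2^{\Theta(\lambda)}$ can be encoded so that any linear
claim about it is checked, given an auxiliary proof, with $O(1)$ queries.
Every purported encoding is bound to a short list of vectors. All checks are
affine over $\F_2$, which lets us pass to parity equations without losing
completeness. We apply this encoding to the nearest codeword problem.

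\paragraph{Scope.}
The arity is a large constant that depends on $\varepsilon$ and $\gamma$.
Nothing is claimed for $k=3$. The reduction is not polynomial-time, so it does
not prove the Sliding Scale Conjecture of~\cite{BGLR93}.

\paragraph{Roadmap.}
Section~\ref{sec:def} states the theorems and the results we quote.
Section~\ref{sec:guide} outlines the argument. Section~\ref{sec:short}
encodes short messages. Section~\ref{sec:long} extends the encoding to long
messages and gives the reduction. Section~\ref{sec:related} discusses earlier
work. The appendices prove two linear-algebraic propositions used in
Section~\ref{sec:short}.

\section{Models and theorem statements}\label{sec:def}

\paragraph{Linear systems.}
An instance may list an equation more than once, and $m$ counts repetitions.
Logarithms are to base $2$.

\begin{theorem}[Square-root soundness]\label{thm:main}
For all $\varepsilon,\gamma\in(0,1/2)$ and $B\ge1$ there is $k_0$ such that,
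for each fixed $k\ge k_0$, a randomized algorithm maps a 3CNF formula
$\varphi$ of size $n$ in time $2^{O(n^\varepsilon)}$ to a Max-$k$-Lin instance
with $m$ equations. With probability at least $2/3$:
\begin{enumerate}[label=(\roman*)]
\item if $\varphi$ is satisfiable, some assignment satisfies at least a
 $1-(\log m)^{-B}$ fraction of the equations;
\item if $\varphi$ is unsatisfiable, every assignment satisfies a fraction
 within $m^{-1/2+\gamma}$ of $\frac12$.
\end{enumerate}
\end{theorem}

\begin{corollary}[The approximation exponent]\label{cor:ratio}
Assume $\mathrm{NP}\not\subseteq\bigcap_{\varepsilon>0}
\mathrm{BPTIME}(2^{n^\varepsilon})$. For every $\gamma\in(0,1/2)$ and every
sufficiently large constant $k$, no randomized polynomial-time algorithm
approximates either of the following within a factor $m^{1/2-\gamma}$: the
advantage over $\frac12$ in Max-$k$-Lin, or the classical bias of a $k$-player
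XOR game given by a list of $m$ question tuples.
\end{corollary}
\begin{proof}
By assumption, 3SAT is not in $\mathrm{BPTIME}(2^{n^{2\varepsilon}})$ for some
$\varepsilon\in(0,1/2)$. Theorem~\ref{thm:main} with parameters $\varepsilon$
and $\gamma/2$ gives the first statement.

For the second, the referee sends the variables of a random equation to the
players in random order. The bias of an assignment is a multilinear form $P$
of degree $k$ in $\pm1$ variables. The bias of strategies $x_1,\dots,x_k$ is
$\frac1{k!}\E[\sigma_1\cdots\sigma_k P(\sum_i\sigma_ix_i)]$, where the
$\sigma_i$ are independent uniform signs. Hence the bias of the game lies
between $\max|P|$ and $\frac{k^k}{k!}\max|P|$.
\end{proof}

\paragraph{Linear commitments.}
Let $\lambda$ be a size parameter and $\F$ a field of characteristic two. A
\emph{claim of width $t$} about $w\in\F^n$ is a system of $t$ linear equations
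over $\F$. A \emph{linear commitment of width $t$ for $\F^n$} consists of an
encoding $w\mapsto\com(w)$ and a randomized verifier. The verifier receives a
claim. It has oracle access to a purported commitment and to a second string,
the \emph{opening}. We require the following, for some constant $\kappa$.
\begin{enumerate}[label=(C\arabic*),leftmargin=3em]
\item \emph{Size and linearity.} Both strings have $2^{O(\lambda)}$ symbols of
 $O(\lambda)$ bits. The verifier reads $O(1)$ symbols. It accepts exactly when
 a system of $\F_2$-affine equations holds in the bits of those symbols and of
 the claim's right-hand side. The positions and the system depend only on the
 coins and the claim's left-hand side, and are computable in time
 $2^{O(\lambda^2)}$.
\item \emph{Completeness.} If $w$ satisfies the claim, some opening makes the
 verifier accept $\com(w)$ with probability $1$.
\item \emph{Binding.} For every purported commitment and every
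 $\rho\in[2^{-\lambda/\kappa},\frac12]$ there is a list of at most
 $\rho^{-\kappa}$ vectors in $\F^n$ with this property: each claim that is
 accepted with probability at least $\rho$ for some opening is satisfied by a
 vector in the list.
\end{enumerate}

\begin{theorem}[Commitments to polynomially long messages]\label{thm:commit}
There are explicit integers $\lambda_1<\lambda_2<\cdots$ with
$\lambda_{j+1}\le\lambda_j^4$, and for each $\lambda=\lambda_j$ a field $\F$ of
characteristic two with $2^{\lambda/500}\le|\F|\le2^\lambda$, such that the
following holds. For every fixed integer $A\ge1$, all large $j$ and all
$n\le\lambda^A$, there is a linear commitment of width one for $\F^n$. Its
constants depend only on $A$.
\end{theorem}

\paragraph{Results used without proof.}
\begin{enumerate}[label=(R\arabic*),leftmargin=3em]
\item \emph{Nearest codeword} \cite[Chapter~7]{Ope26}. There is a
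 polynomial-time reduction from 3SAT to triples $(G,b,r_0)$ with
 $G\in\F_2^{N_0\times n_0}$ and $b\in\F_2^{N_0}$. The least Hamming weight of
 $Gw-b$ is at most $r_0$ for satisfiable formulas, and exceeds
 $N_0^{1/200}r_0$ for unsatisfiable ones. Song~\cite{Son26} improves the
 exponent. Any positive exponent would suffice here.
\item \emph{Polynomial Freiman--Ruzsa} \cite{GGMT25}, combined with the
 Balog--Szemer\'edi--Gowers theorem~\cite{TV06}. Let $\rho\le\frac12$. If
 $\alpha_1+\alpha_2=\alpha_3+\alpha_4$ has at least $\rho|\Gamma|^3$ solutions
 in a nonempty set $\Gamma\subseteq\F_2^N$, then some coset of a subspace of
 size at most $|\Gamma|$ contains at least $\rho^{O(1)}|\Gamma|$ points of
 $\Gamma$.
\item \emph{Plane versus point} \cite{RS97,MR08}. For each $D\ge3$ there is
 $\kappa_D$ such that the following holds when $d\le|\F|^{1/\kappa_D}$ and
 $\delta\ge\kappa_D|\F|^{-1/\kappa_D}$. Let $f:\F^D\to\F$, and let
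 $\mathcal A$ assign a polynomial of degree at most $d$ to each affine plane.
 There is a set $\mathcal Q$ of at most $\kappa_D/\delta$ polynomials of degree
 at most $d$ such that, for a random plane $\Pi$ and a random $r\in\Pi$,
 \[
  \Pr\bigl[\mathcal A(\Pi)(r)=f(r)\ \text{ and }\
  f(r)\ne Q(r)\text{ for all }Q\in\mathcal Q\bigr]\le\delta.
 \]
\item \emph{Monotone expanders} \cite{BY13}. There is $c_0>0$ such that, for all
 large $p$, there are $O(1)$ explicit strictly increasing partial maps $\psi_i$
 on $\{0,\dots,p-1\}$ with $|\bigcup_i\psi_i(I)|\ge(1+c_0)|I|$ whenever
 $|I|\le p/2$.
\end{enumerate}

\section{Proof guide: why errors of linear rank are harmless}\label{sec:guide}

\paragraph{Difference operators are local.}
Let $\xi$ generate the multiplicative group of a finite field $K$, and put
$(Sf)(X)=f(\xi X)$. We store a message in the coefficients of an operator
$L=\sum_uL_u(X)S^u$ of low order. On polynomials of degree below $a$, such
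operators have about $a^2$ parameters, although an input or an output has only
about $a$. If $f$ vanishes on a long run of consecutive powers of $\xi$, then
$Lf$ vanishes on the interior of that run. We test this for a constant number
of runs.

\paragraph{Approximate locality gives an exact fraction.}
Suppose that a $K$-linear map $M$ passes these tests up to an error of small
linear rank. Counting zeros of a determinant gives low-order operators $P,Q$
with $P(Mf)=Qf$ for \emph{every} input $f$. Thus $M$ has a symbol $P^{-1}Q$ in
a division ring. An identity with few terms that holds up to small rank then
holds exactly for the symbols. Certain coefficients of a commutator always
vanish, so one commutator identity certifies many linear forms in the message.

\paragraph{The prover need not be $K$-linear.}
The linearity test yields only $\F_2$-linear maps, and $K$ must grow. Testing
one random scalar has error $1/|K|$, which is far too large. We instead use
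several copies of $M$ and test a different scalar on each. Then we must certify
that the copies are equal, using $O(1)$ identities. Commutation with a
permutation does not suffice, because errors accumulate along its powers. We
first embed $M$ in a rank-metric code. Approximate codewords have either very
small or large rank, and this gap stops the accumulation.

\paragraph{From commitments to parity equations.}
A low-degree extension and the sum-check protocol lengthen the message. By
(R1), a sparse random $\F$-combination of the equations $Gw=b$ is almost always
true for a near solution, and is true with probability $2^{-\Omega(\lambda)}$
for any far one. Hadamard encoding turns the verifier into parity equations.
Finally we add a constant number of independent copies and subsample.

\section{Commitments from difference operators}\label{sec:short}

\paragraph{Parameters.}
Let $\mu$ be a large power of $3$, let $K=\F_{4^\mu}$, and let $\xi$ generate
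$K^*$. Its order is $hh'$, where $h=2^\mu-1$ and $h'=2^\mu+1$ are coprime. The
order of $2$ modulo $3\mu$ is $2\mu$, so $K=\F_2(\zeta)$ for an element $\zeta$
of order $3\mu$. Let $p$ be the least prime above $3\mu$, and put
\[
 s=p^2,\qquad e=\lfloor hh'/12000\rfloor,\qquad a=100e,\qquad
 \Delta=\lfloor e/2\rfloor .
\]
Write $K[X]_{<a}$ for the polynomials of degree below $a$. Set
\[
 V=K[X]_{<2a},\qquad \nu=\dim_{\F_2}V=4a\mu,\qquad
 \lambda=s\nu=\Theta(\mu^34^\mu).
\]
Fix an irreducible $\varpi\in K[X]$ of degree $\Delta$. Let $\F$ be the
extension of degree $s$ of the field $\F'=K[X]/(\varpi)$. Then
$\log|\F|=\lambda\Delta/(2a)\in[\lambda/500,\lambda]$. As $\mu$ runs through
the large powers of $3$, these are the pairs $(\lambda,\F)$ of
Theorem~\ref{thm:commit}.

\subsection{Local maps are fractions}

An \emph{operator} is a finite sum $\sum_uq_uS^u$ with $u\in\mathbb Z$ and
$q_u\in K(X)$. It acts on $K(X)$ by $f\mapsto\sum_uq_u(X)f(\xi^uX)$. Operators
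multiply by the rule $Sq(X)=q(\xi X)S$. We treat them as formal expressions.
They form a subring of the division ring $\mathcal D=K(X)((S))$ of skew Laurent
series. An operator is \emph{small} if its exponents lie in $[-e,e]$ and its
coefficients are polynomials of degree at most $e$.

\begin{lemma}[Kernel bound]\label{lem:kernel}
A nonzero operator with exponents in an interval $[u_0,u_0+r]$ has a kernel of
$K$-dimension at most $r$ in $K[X]_{<a}$.
\end{lemma}
\begin{proof}
After multiplying on the left, we may assume that $u_0=0$ and that the $q_u$
are polynomials. Let $d$ be their largest degree. Let $\chi(z)=\sum_u\chi_uz^u$,
where $\chi_u$ is the coefficient of $X^d$ in $q_u$. If $f$ is monic of degree
$i$, the coefficient of $X^{d+i}$ in its image is $\chi(\xi^i)$. The elements
$\xi^i$ with $0\le i<a$ are distinct, and $\chi\ne0$. So the nonzero
polynomials in the kernel have at most $r$ different degrees.
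\end{proof}

For $0\le i<2000$, the $i$th \emph{window} is $\{\xi^{6ei+u}:0\le u<6e\}$. Its
\emph{interior} consists of the points with $e\le u<5e$. The windows are
disjoint. For a $K$-linear map $M:V\to V$ and each window, consider this test.
\begin{enumerate}[label=(T1),leftmargin=3em]
\item For $f\in K[X]_{<a}$ vanishing on the window, $Mf$ vanishes on its
 interior.
\end{enumerate}
The \emph{$K$-defect} of a test is the codimension over $K$ of the inputs that
pass, among all admissible inputs. Call $M$ \emph{local} if (T1) has
$K$-defect at most $e$ for every window.

\begin{lemma}[Existence of a symbol]\label{lem:symbol}
If $M$ is local, there are operators $P\ne0$ and $Q$ with exponents in $[0,5e)$
such that
\[
 \boxed{P(Mf)=Qf\qquad\text{for all }f\in K[X]_{<a}.}
\]
\end{lemma}
\begin{proof}
Form the $a\times10e$ matrix whose row for $f\in\{1,X,\dots,X^{a-1}\}$ consists
of $S^uf$ and $S^u(Mf)$ for $0\le u<5e$. Its entries have degree below $2a$, so
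each $10e\times10e$ minor has degree below $2000e^2$.

Fix a window. The map that sends $f$ to the values of $f$ and $Mf$ on the window
has rank at most $9e$. Indeed, the values of $f$ contribute at most $6e$. When
they vanish, the interior values of $Mf$ contribute at most $e$, and only $2e$
other values remain.

Now evaluate the matrix at $x=\xi^{6ei+v}$ with $0\le v<e$. All its entries are
values on the $i$th window, so it has rank at most $9e$. Hence every
$10e\times10e$ minor vanishes at $x$ with multiplicity at least $e$. There are
$2000e$ such points, so every such minor is zero.

The columns are therefore dependent over $K(X)$. This gives $(P,Q)\ne(0,0)$
with the stated identity. If $P=0$, then $Q\ne0$ annihilates $K[X]_{<a}$,
contrary to Lemma~\ref{lem:kernel}.
\end{proof}

For each local $M$ fix one such pair, and call $P^{-1}Q\in\mathcal D$ the
\emph{symbol} of $M$.

\begin{lemma}[Approximate identities become exact]\label{lem:transfer}
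For $i$ in a set of at most three indices, let $M_i$ be local with symbol
$\sigma_i$, let $A_i$ be a power of $X$, and let $B_i$ be small. Let $A_0$ be an
operator with exponents in $[-e,e]$. Suppose that $\sum_iA_iM_i(B_if)=A_0f$ on a
subspace of $K[X]_{<a-e}$ of codimension at most $e$. Then
$\sum_iA_i\sigma_iB_i=A_0$ in $\mathcal D$.
\end{lemma}
\begin{proof}
Write $\sigma_i=P_i^{-1}Q_i$. The operators with exponents in $[0,15e]$ form a
left $K(X)$-space of dimension $15e+1$. In this space, those of the form
$R_iP_iA_i^{-1}$, where $R_i$ has exponents in $[0,15e]$, have codimension below
$5e$. So some nonzero $\Pi$ in the space satisfies $\Pi A_i=R_iP_i$ for every
$i$. Then
\[
 \Pi\Bigl(\sum_iA_i\sigma_iB_i-A_0\Bigr)=\sum_iR_iQ_iB_i-\Pi A_0
\]
is an operator with exponents in $[-e,21e]$. For $f\in K[X]_{<a-e}$ we have
$B_if\in K[X]_{<a}$, and hence $R_iQ_iB_if=\Pi A_iM_i(B_if)$. So this operator
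annihilates a space of dimension at least $98e>22e$. It is zero by
Lemma~\ref{lem:kernel}, and we may cancel $\Pi$.
\end{proof}

\subsection{Reading linear forms from a commutator}

Put $g=s\lfloor\lambda^{1/3}\rfloor$. For large $\mu$ we have $h'g\le e/2$ and
$3sh\le e/2$. In particular $g\le h$ and $3s\le h'$. To a matrix
$c\in K[X]_{<\Delta}^{3s\times g}$ and a vector $y\in K[X]_{<e}^{3s}$ attach the
small operators
\[
 C=\sum_{l=0}^{3s-1}\sum_{i=0}^{g-1}S^{-h'i}c_{li}S^{hl},\qquad
 Y=\sum_{l=0}^{3s-1}y_lS^{hl},\qquad Z=X^{h'} .
\]
The \emph{operator tests for $(c,y)$} concern two $K$-linear maps
$M,M':V\to V$. They are (T1) for both maps and all windows, together with two
tests on $f\in K[X]_{<a-e}$:
\begin{enumerate}[label=(T\arabic*),start=2,leftmargin=3em]
\item $M(X^hf)=X^hM(f)$;
\item $ZM(Cf)-ZYf=M'(Zf)-ZM'(f)$.
\end{enumerate}
Both are equalities in $K[X]$.

\begin{lemma}[Certifying a matrix--vector product]\label{lem:product}\leavevmode
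\begin{enumerate}[label=(\alph*)]
\item For each $w\in K[X]_{<\Delta}^g$ there is a map $M_w$ such that, for every
 $c$, some $M'$ makes all operator tests for $(c,cw)$ hold exactly.
\item To each $K$-linear $M$ one can assign $w(M)\in K(X)^g$ so that, for all
 $c$, $y$ and $M'$, if every operator test for $(c,y)$ has $K$-defect at most
 $e$, then $y=c\,w(M)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $q\in K(X)$ we have
\begin{equation}\label{eq:comm}
 (qS^u)X^v-X^v(qS^u)=(\xi^{uv}-1)X^vqS^u .
\end{equation}
The scalar vanishes for $v=h$ exactly when $h'\mid u$, and for $v=h'$ exactly
when $h\mid u$.

Consider any series $\sigma=\sum_{i'}w_{i'}S^{h'i'}\in\mathcal D$. The terms of
$\sigma C$ have exponents $h'(i'-i)+hl$. If such an exponent equals $hl_0$ with
$0\le l_0<3s$, then $h'\mid l-l_0$. This forces $l=l_0$ and $i'=i$. Hence
\begin{equation}\label{eq:coef}
 \text{the coefficient of $S^{hl}$ in $\sigma C$ is }
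 \sum_{i=0}^{g-1}c_{li}w_i\qquad(0\le l<3s).
\end{equation}

For (a), let $L=\sum_{i=0}^{g-1}w_iS^{h'i}$ and $y=cw$. By \eqref{eq:comm}, $L$
commutes with $X^h$. Since $g\le h$, an exponent $h'(i'-i)+hl$ in $LC$ is
divisible by $h$ only if $i'=i$. So \eqref{eq:coef} gives
$LC-Y=\sum_{h\nmid u}q_uS^u$. Put
$W=\sum_{h\nmid u}(\xi^{h'u}-1)^{-1}q_uS^u$. Then $WZ-ZW=Z(LC-Y)$ by
\eqref{eq:comm}. Both $L$ and $W$ are small, and small operators satisfy (T1).
Let $M_w$ and $M'$ agree with $L$ and $W$ on $K[X]_{<a}$, and vanish on the
higher monomials.

For (b), suppose that $M$ is local and that its symbol has the form
$\sigma=\sum_{i'}w_{i'}S^{h'i'}$. Then put $w(M)=(w_0,\dots,w_{g-1})$. Otherwise
put $w(M)=0$. If all defects are at most $e$, both maps are local, with symbols
$\sigma$ and $\sigma'$. Lemma~\ref{lem:transfer} gives
\[
 \sigma X^h=X^h\sigma,\qquad Z(\sigma C-Y)=\sigma'Z-Z\sigma'.
\]
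By \eqref{eq:comm}, the first identity shows that $\sigma$ has the required
form. The second shows that $S^{hl}$ has coefficient zero in $\sigma C-Y$. Now
apply \eqref{eq:coef}.
\end{proof}

\subsection{From arbitrary tables to $K$-linear maps}

A \emph{matrix test} on two binary matrices $\bM,\bM'$ is an identity
$\sum_{i=1}^tA_i\bM_iB_i=A_0$, where each $\bM_i$ is $\bM$ or $\bM'$ and the
other matrices are given. It has $t$ \emph{terms}. Its \emph{defect} is the
$\F_2$-rank of the difference of the two sides. The next two propositions are
proved in Appendices~\ref{app:tables} and~\ref{app:copies}.

\begin{proposition}[From tables to matrices]\label{prop:tables}
For every $t$ there is $\kappa_1$ with the following property. Every collection
of matrix tests on $N\times N$ matrices, with at most $t$ terms in total, has a
verifier that reads $O(t)$ entries of two tables $T,T':\F_2^N\to\F_2^N$. The
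positions do not depend on the right-hand sides $A_0$. For fixed coins,
acceptance is an affine condition on the entries read and the $A_0$.
\begin{enumerate}[label=(\alph*)]
\item The tables of two matrices that satisfy the tests are always accepted.
\item For every $T$ and $\rho\in(0,\frac12]$ there is a list of at most
 $\rho^{-\kappa_1}$ matrices such that, whenever some collection and some $T'$
 give acceptance probability at least $\rho$, there are $\bM$ in the list and
 $\bM'$ for which every defect is at most $\kappa_1\log(1/\rho)$.
\end{enumerate}
\end{proposition}

Identify $V$ with $\F_2^\nu$. Then $I_s\otimes M$, which applies $M$ to $s$
inputs in parallel, is a binary matrix of order $\lambda$.

\begin{proposition}[Equal $K$-linear copies]\label{prop:copies}
There is an absolute constant $\kappa_2$ such that the following holds for
every sufficiently small $\eta>0$ and all $\mu\ge\mu_0(\eta)$. In time
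$2^{O(\lambda^2)}$ one can construct $O(1/\eta)$ matrix tests, each with at most
two terms, on a matrix $\bM$ of order $100\lambda$, and a map
$\bM\mapsto\bM^\flat=A_*\bM B_*$, with these properties.
\begin{enumerate}[label=(\alph*)]
\item For every $K$-linear $M:V\to V$, some $\bM$ satisfies all tests and has
 $\bM^\flat=I_s\otimes M$.
\item If every defect is at most $\eta\lambda$, then
 $\rk(\bM^\flat-I_s\otimes M)\le\kappa_2\eta\lambda$ for some $K$-linear $M$.
\end{enumerate}
\end{proposition}

\subsection{Putting the tests together}

\begin{proposition}[Short messages]\label{prop:short}
For $n_1=\lfloor\lambda^{1/3}\rfloor$ there is a linear commitment of width two
for $\F^{n_1}$, with absolute constants.
\end{proposition}
\begin{proof}
Fix $\eta$ small enough for Proposition~\ref{prop:copies} and such that
$200(3\kappa_2+1)\eta\le1$. A basis of $\F$ over $\F'$ identifies $\F^{n_1}$
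with $(\F')^g$, and turns each $\F$-linear form into $s$ forms over $\F'$. We
represent elements of $\F'$ by polynomials of degree below $\Delta$.

\emph{The scheme.}
Lift the message to $w\in K[X]_{<\Delta}^g$. The commitment is the table $T$ of
the matrix $\bM$ that Proposition~\ref{prop:copies}(a) gives for $M_w$.

Given a claim, the verifier draws $r\in\F$. It appends to the two forms of the
claim the form with coefficients $(1,r,\dots,r^{n_1-1})$. The three forms lift
to a matrix $c\in K[X]_{<\Delta}^{3s\times g}$. For each $r$, the opening
contains one symbol $y\in K[X]_{<e}^{3s}$ and one table $T'$. The verifier
checks that the first $2s$ entries of $y$ reduce modulo $\varpi$ to the claimed
values. It then runs the verifier of Proposition~\ref{prop:tables} on these
matrix tests:
\begin{itemize}
\item the tests of Proposition~\ref{prop:copies}, for $\bM$ and for $\bM'$;
\item the operator tests for $(c,y)$, each applied to $s$ inputs in parallel,
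 with $\bM^\flat$ and $(\bM')^\flat$ in place of $I_s\otimes M$ and
 $I_s\otimes M'$.
\end{itemize}
There are $O(1)$ terms. The symbol $y$ enters only the right-hand side of (T3),
and it does so linearly. Thus (C1) holds. Parts (a) of Lemma~\ref{lem:product}
and of the two propositions give (C2).

\emph{The list.}
Fix $T$ and $\rho\in[2^{-\lambda/\kappa},\frac12]$, where $\kappa$ is a large
constant. Take the list of Proposition~\ref{prop:tables}(b) for $T$ and
$\rho/2$. For each $\bM$ in it that satisfies the conclusion of
Proposition~\ref{prop:copies}(b), fix one such $M$. Let
$\mathcal W\subseteq K(X)^g$ be the set of the resulting vectors $w(M)$. Our list
consists of the reductions modulo $\varpi$ of the members of $\mathcal W$ that
have no pole at $\varpi$. It depends only on $T$ and $\rho$, and its size is at
most $(2/\rho)^{\kappa_1}\le\rho^{-\kappa}$.

\emph{Binding.}
Suppose that a claim is accepted with probability at least $\rho$. Call $r$
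\emph{good} if the acceptance probability given $r$ is at least $\rho/2$. At
least a $\rho/2$ fraction of all $r$ are good. For a good $r$ we obtain $\bM$ and
$\bM'$ with all defects at most $\kappa_1\log(2/\rho)\le\eta\lambda$. Let $M$ and
$M'$ be the associated $K$-linear maps. Replace $\bM^\flat$ and $(\bM')^\flat$ by
$I_s\otimes M$ and $I_s\otimes M'$. Each operator test has at most three terms,
so its defect is now at most $(3\kappa_2+1)\eta\lambda$. That defect equals
$2\mu s$ times the $K$-defect, and $\lambda=2\mu s\cdot200e$. So every
$K$-defect is at most $e$. Lemma~\ref{lem:product}(b) gives $y=cw$ for some
$w\in\mathcal W$.

Suppose that this $w$ has a pole at $\varpi$, of largest order $v\ge1$. Then
$\varpi^vw$ reduces to a nonzero vector $\bar w\in\F^{n_1}$. Since $y$ is a
vector of polynomials, $c\,\varpi^vw\equiv0\pmod\varpi$. In particular
$\sum_i\bar w_ir^i=0$. So each $w$ with a pole accounts for fewer than $n_1$
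values of $r$. For large $\kappa$ we have $n_1|\mathcal W|<\rho|\F|/2$. Hence
some good $r$ yields a $w$ without a pole, and its reduction satisfies the claim.
\end{proof}

\section{Long messages and the reduction}\label{sec:long}

\subsection{Lengthening the message}

\begin{proof}[Proof of Theorem~\ref{thm:commit}]
Choose $H\subseteq\F$ of size $\lceil\lambda^{1/7}\rceil$, and put $D=7A$ and
$d=D|H|$. Pad the message with zeros and regard it as a function $w:H^D\to\F$.
Let $f$ be its polynomial extension with individual degrees below $|H|$. A
bivariate polynomial of degree $d$, or a univariate one of degree $2d$, has fewer
than $n_1$ coefficients. We can therefore apply Proposition~\ref{prop:short} to
its coefficient vector. Padding coordinates are ignored when decoding.

\emph{The scheme.}
The commitment consists of the table of $f$ on $\F^D$ and, for each affine plane
$\Pi$, a short commitment to $f|_\Pi$. Write the claim as
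$\sum_{x\in H^D}c(x)w(x)=v_0$, and extend $c$ to a polynomial in the same way.
For $r\in\F^D$ and $1\le i\le D$, put
\[
 s_i(z)=\sum_{x\in H^{D-i}}(cf)(r_1,\dots,r_{i-1},z,x),\qquad v_i=s_i(r_i).
\]
The opening contains a short commitment to $s_i$ for each
$(r_1,\dots,r_{i-1})$, the symbol $v_i$ for each $(r_1,\dots,r_i)$, and openings
for all the short claims below.

The verifier draws $r\in\F^D$ and a random plane $\Pi$ through $r$. For each $i$
it verifies the short claim
\[
 \sum_{z\in H}s_i(z)=v_{i-1},\qquad s_i(r_i)=v_i .
\]
It verifies the short claim that the polynomial for $\Pi$ takes the value $f(r)$
at $r$. Finally it checks $v_D=c(r)f(r)$. Proof symbols enter the short claims
only as right-hand sides, so (C1) holds. Property (C2) is immediate.

\emph{The list.}
Now let $f$ be an arbitrary table and let the short commitments be arbitrary.
Let $\rho\in[2^{-\lambda/\kappa},\frac12]$ with $\kappa=\kappa(A)$ large. Give
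every short commitment its list for the threshold $\rho/(4(D+1))$. These lists
have size at most $\ell=\rho^{-O(1)}$. For $u\le\ell$, the $u$th members of the
plane lists form a plane table, with zero used for missing members. Apply (R3) to
each of these tables with $\delta=\rho/(4\ell)$. Let $\mathcal Q$ be the union of
the resulting sets. It has size $\rho^{-O(1)}$ and depends only on the commitment
and $\rho$. Our list consists of the messages read from $Q|_{H^D}$ for
$Q\in\mathcal Q$.

\emph{Binding.}
Suppose that no $Q\in\mathcal Q$ satisfies the claim. Outside an event of
probability $\rho/4$, acceptance implies that each of the $D+1$ short claims is
satisfied by a member of its list. Outside a further event of probability
$\rho/4$, it also implies $f(r)=Q(r)$ for some $Q\in\mathcal Q$.

Let $s_i^Q$ and $v_i^Q$ be the honest values for this $Q$, with
$v_0^Q=\sum_{x\in H^D}c(x)Q(x)$. Then $v_0\ne v_0^Q$ and $v_D=v_D^Q$. So for some
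$i$ we have $v_{i-1}\ne v_{i-1}^Q$ and $v_i=v_i^Q$. The listed polynomial that
satisfies the $i$th claim differs from $s_i^Q$, but agrees with it at $r_i$.
Both that list and $s_i^Q$ are determined by $Q$ and $r_1,\dots,r_{i-1}$. A union
bound gives this event probability at most $D\ell|\mathcal Q|\cdot2d/|\F|$, which
is below $\rho/2$ for large $\kappa$. The acceptance probability is therefore
below $\rho$.
\end{proof}

\subsection{From nearest codewords to parity equations}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply (R1). We may assume that $n_0\le N_0\le n^{C_0}$ for a constant $C_0$, that
$r_0\ge1$, and that $N_0$ is large. Dependent columns can be deleted, and the
other excluded cases can be solved directly. Put
\[
 \varepsilon'=\min\Bigl\{\frac{\varepsilon}{2C_0},\frac1{200(B+2)}\Bigr\},
\]
and let $\lambda$ be the largest $\lambda_j\le N_0^{\varepsilon'}$. Then
$\lambda^2\le n^\varepsilon$ and $N_0^{1/200}\ge\lambda^{B+2}$. Also
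$n_0\le\lambda^A$ for $A=\lceil4/\varepsilon'\rceil$. Use the commitment of
Theorem~\ref{thm:commit} for $\F^{n_0}$.

\emph{Step 1: a list of claims.}
Draw $\alpha\in\F^{N_0}$ with independent coordinates. Each is uniform in $\F$
with probability $\theta=1/(r_0\lambda^{B+1})$, and is zero otherwise. Consider
the claim $\alpha^{\mathsf T}Gw=\alpha^{\mathsf T}b$. If $\varphi$ is
satisfiable, a nearest $w$ violates it with probability at most
$\theta r_0=\lambda^{-B-1}$.

Suppose that $\varphi$ is unsatisfiable, and let $w\in\F^{n_0}$. Apply to $w$,
coordinatewise, an $\F_2$-linear map $\F\to\F_2$ that sends $1$ to $1$. This
preserves every satisfied row of $Gw=b$. So $Gw-b$ has weight above
$\lambda^{B+2}r_0$, and the claim holds with probability at most
$\exp(-\lambda)+1/|\F|$.

Sample $|\F|^2$ claims independently. By Hoeffding's inequality and a union
bound over $\F^{n_0}$, with probability $1-o(1)$ the fraction of claims satisfied
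by each $w$ is within $|\F|^{-1/2}$ of its expectation. Assume that this happens.

\emph{Step 2: a verifier with affine checks.}
A proof consists of one commitment and an opening for each sampled claim. The
verifier checks a random sampled claim. If $\varphi$ is satisfiable, some proof
is rejected with probability at most $2\lambda^{-B-1}$. If not, (C3) bounds the
acceptance probability of every proof by $\rho+2\rho^{-\kappa}|\F|^{-1/2}$. For a
suitable $\rho$ this is at most $2^{-c_1\lambda}$, where $c_1>0$ is a constant.
By merging repeated queries and adding unused ones, we may assume that the
verifier reads exactly $q=O(1)$ distinct positions. We pad all symbols to a common
length $b_0=O(\lambda)$.

\emph{Step 3: parity equations.}
For each position $j$ and each $x\in\F_2^{b_0}$, introduce Boolean variables
$f_j(x)$ and $f'_j(x)$. There are at most $2^{C_1\lambda}$ of them, for a constant
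$C_1$. Run the verifier to obtain positions $j_1,\dots,j_q$ and an affine system
in the symbols $a_1,\dots,a_q$. Let $\sum_i\langle u_i,a_i\rangle=u_0$ be a
uniformly random linear combination of its equations. Draw uniform
$x_1,\dots,x_q$ and output
\begin{equation}\label{eq:parity}
 \sum_{i=1}^q\bigl(f_{j_i}(x_i)+f'_{j_i}(x_i+u_i)\bigr)=u_0 .
\end{equation}
This equation has $2q$ distinct variables. If $f_j$ and $f'_j$ are both the
Hadamard encoding of the $j$th symbol of a proof, it holds whenever the verifier
accepts that proof.

For an arbitrary assignment put $F_j=(-1)^{f_j}$ and $F'_j=(-1)^{f'_j}$. The
\emph{bias} of \eqref{eq:parity} is the probability that it holds minus the
probability that it fails. By Fourier expansion it equals
\[
 \E\sum_{(a_1,\dots,a_q)\text{ accepted}}\ \prod_{i=1}^q
 \widehat{F_{j_i}}(a_i)\widehat{F'_{j_i}}(a_i),
\]
where the expectation is over the verifier's coins. By Parseval and
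Cauchy--Schwarz, $\sum_a|\widehat{F_j}(a)\widehat{F'_j}(a)|\le1$. Choose a proof
with independent symbols, where the $j$th symbol equals $a$ with probability at
least $|\widehat{F_j}(a)\widehat{F'_j}(a)|$. Its expected acceptance probability
is at least the absolute bias. So, if $\varphi$ is unsatisfiable, the absolute bias
is at most $2^{-c_1\lambda}$.

\emph{Step 4: powering and sampling.}
Let $t=\lceil C_1/(c_1\gamma)\rceil$. Take $t$ disjoint copies of the variables,
and add $t$ independent equations \eqref{eq:parity}, one from each copy. The sum
has arity $k_0=2qt$, and there are $n'\le t2^{C_1\lambda}$ variables. Biases
multiply. If $\varphi$ is unsatisfiable, every assignment therefore has absolute
bias at most $\beta=2^{-c_1t\lambda}$. If $\varphi$ is satisfiable, some assignment
fails with probability at most $2t\lambda^{-B-1}$.

Output $m=\lceil4n'/\beta^2\rceil$ independent samples. By Hoeffding's inequality,
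except with probability $2^{n'+1}\exp(-2n')=o(1)$, the bias of every assignment on
the sample is within $\beta$ of its expectation. In the unsatisfiable case, every
satisfied fraction then differs from $\frac12$ by at most
\[
 \beta\le\sqrt{5n'/m}\le m^{-1/2+\gamma},
\]
because $m^{2\gamma}\ge2^{4\gamma c_1t\lambda}\ge2^{4C_1\lambda}\ge5n'$. In the
satisfiable case, some assignment violates a fraction at most
$2t\lambda^{-B-1}+\beta$. This is at most $(\log m)^{-B}$, since
$\log m=O(\lambda)$. The running time is
$\mathrm{poly}(n)\,2^{O(\lambda^2)}=2^{O(n^\varepsilon)}$.

For $k>k_0$, add the same $k-k_0$ new variables to every equation. They can only
change the sign of the bias.
\end{proof}

\section{Comparison with prior work}\label{sec:related}

\paragraph{Hardness of linear equations.}
The closest earlier results are those of H{\aa}stad and Venkatesh~\cite{HV04}.
Their bound $2^{(\log m)^{1-\delta}}$ holds already for $k=3$ and uses a
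quasi-polynomial reduction. For almost satisfiable systems of arity three, Khot
and Ponnuswami~\cite{KP06} obtained advantage $2^{-\Omega(\sqrt{\log m})}$, also by
a quasi-polynomial reduction. Harsha, Khot, Lee and
Thiruvenkatachari~\cite{HKLT19} proved NP-hardness with advantage $(\log m)^{-c}$
for every constant $c$. Theorem~\ref{thm:main} needs a stronger assumption and a
larger arity than these results. In return it gives a polynomially small advantage
with the optimal exponent. We know of no earlier worst-case hardness result that
combines bounded arity, near-perfect completeness and polynomially small advantage.
Hadamard encoding of a verifier with linear checks, as in Step~3, is a standard
device; see~\cite{KP06,HKLT19}. Powering and sampling are standard as well.

\paragraph{Low-error PCPs.}
Dinur, Fischer, Kindler, Raz and Safra~\cite{DFKRS11} achieve error
$2^{-(\log N)^{1-\delta}}$ with $O(1)$ queries. Dinur, Harsha and
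Kindler~\cite{DHK15} achieve error $1/\mathrm{poly}(N)$ with
$(\log\log N)^{O(1)}$ queries. Both constructions have polynomial size.
Theorem~\ref{thm:commit} has constant query complexity and polynomially small
error together, but its messages have only polylogarithmic length in $N$. Property
(C3) is a variant of the list-decoding soundness of~\cite{MR10,DH13}. The
lengthening step is the usual combination of the sum-check
protocol~\cite{LFKN92} with a low-degree test.

\paragraph{Linear-algebraic tools.}
The determinant in Lemma~\ref{lem:symbol} is a folded Wronskian, and counting its
zeros follows the subspace designs of Guruswami and Kopparty~\cite{GK16}. We apply
it to the graph of an unknown map. The passage from the linearity
test~\cite{BLR93} to an affine map through additive combinatorics follows
Samorodnitsky~\cite{Sam07}, with the bounds of~\cite{GGMT25}.
Appendix~\ref{app:copies} uses the leading-coordinate argument of Dvir and
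Shpilka~\cite{DS11}, a replacement product as in Dvir and Wigderson~\cite{DW10},
and rank condensers in the sense of Forbes and Guruswami~\cite{FG15}. The
minimization in Lemma~\ref{lem:round} is the argument of Polishchuk and
Ryan~\cite[Theorem~3.1]{PR26}. The operator tests and the rank-gap argument for
equal copies are, as far as we know, new.

\paragraph{The complexity assumption.}
The recent refutations of ETH do not affect Corollary~\ref{cor:ratio}. It needs only
one $\varepsilon>0$ for which 3SAT has no randomized $2^{n^\varepsilon}$-time
algorithm. This follows from the randomized form of the weak ETH discussed
in~\cite{MIT26}.

\section{Discussion and open problems}

Two questions remain. The first is whether the gap of Theorem~\ref{thm:main} is
NP-hard. Our commitments carry $\lambda^A$ symbols at a cost that grows with $A$,
whereas a polynomial-time reduction along these lines would need messages of length
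$2^{\Omega(\lambda)}$. The second concerns small arity. For $k=3$, Khot and
Naor~\cite{KN08} approximate the advantage within $O(\sqrt{n/\log n})$ on $n$
variables. Our verifier needs many checks to pass simultaneously, and we do not know
how to merge them into three queries.

\appendix
\section{Complete proof of the passage from tables to matrices}\label{app:tables}

\begin{lemma}[List decoding the linearity test]\label{lem:blr}
For every $T:\F_2^N\to\F_2^N$ and $\rho\in(0,\frac12]$ there is a list of
$\rho^{-O(1)}$ affine maps such that
\[
 \Pr_{x,x'}\bigl[T(x)+T(x')=T(x+x')\text{ and no listed map agrees with $T$ at }x\bigr]
 \le\rho .
\]
\end{lemma}
\begin{proof}
Start with the empty list. Let $\Gamma$ be the graph of $T$, and let $\Gamma'$ be
the part that no listed map covers. Suppose that the inequality fails. Then more
than $\rho4^N$ pairs in $\Gamma'\times\Gamma$ have their sum in $\Gamma$, and
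$|\Gamma'|\ge\rho2^N$. Let $\mathcal E(\cdot,\cdot)$ denote additive energy. Two
applications of Cauchy--Schwarz give
\[
 \mathcal E(\Gamma',\Gamma)\ge\rho^28^N,\qquad
 \mathcal E(\Gamma',\Gamma')\ge
 \frac{\mathcal E(\Gamma',\Gamma)^2}{\mathcal E(\Gamma,\Gamma)}\ge\rho^48^N .
\]
By (R2), a coset of size at most $2^N$ contains $\delta2^N$ points of $\Gamma'$,
where $\delta\ge\rho^{O(1)}$. Its projection to the first coordinate has at least
$\delta2^N$ points, so the fibers have size at most $1/\delta$. The coset is
therefore covered by at most $1/\delta$ graphs of affine maps. One of them contains
at least $\delta^22^N$ points of $\Gamma'$. Add it to the list. The process stops
after $\rho^{-O(1)}$ steps.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tables}]
The verifier draws one uniform \emph{anchor} $x_0\in\F_2^N$. For each test it draws
a uniform vector $z$ and checks $\sum_iA_i\bM_iB_iz=A_0z$. To evaluate $\bM u$, it
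draws a fresh uniform $x$, uses the value $T(x+u)+T(x)$, and checks
\[
 T(x)+T(x_0)=T(x+x_0),\qquad T(x+u)+T(x_0)=T(x+u+x_0).
\]
It evaluates $\bM'u$ from $T'$ in the same way. Part (a) and the structural
assertions are clear.

For (b), apply Lemma~\ref{lem:blr} to both tables with parameter $\rho/(12t)$. The
required list consists of the linear parts of the maps listed for $T$. There are at
most $2t$ linearity checks. Each is made on a uniform pair and is symmetric in its
three points. So, with probability at least $\rho/2$, the verifier accepts and every
entry read agrees with a listed map. By pigeonhole, we can assign one listed map to
each query so that the verifier, answered by these maps, accepts with probability at
least $2^{-r}$, where $r=O_t(\log(1/\rho))$. Here the anchor counts as a single
query to each table.

Acceptance is now an affine system in the coins, so its linear part has rank at
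most $r$. Let $\bM$ be the linear part of the map assigned to the anchor of $T$.
Consider a linearity check on a pair $(x',x_0)$. Let $\mathbf A$ and $\mathbf B$ be
the linear parts assigned to $x'$ and $x'+x_0$. The map
\[
 (x',x_0)\longmapsto(\mathbf A+\mathbf B)x'+(\bM+\mathbf B)x_0
\]
has rank at most $r$, so $\rk(\mathbf A-\bM)\le2r$. Define $\bM'$ from the anchor of
$T'$ in the same way. In the linear part of each test, replace every such
$\mathbf A$ by $\bM$ or $\bM'$. This changes the rank by at most $4tr$. The fresh
vectors $x$ then cancel, and the map $z\mapsto(\sum_iA_i\bM_iB_i-A_0)z$ remains. So
each defect is at most $(4t+1)r$.
\end{proof}

\section{Complete proof of the test for equal $K$-linear copies}\label{app:copies}

All spaces and ranks in this appendix are over $\F_2$. Implicit constants are
absolute, and in particular do not depend on $\eta$. We write $[A,B]=AB-BA$.

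\subsection*{Step 1: rounding an almost equivariant map}

\begin{lemma}\label{lem:round}
Let a finite group $\mathcal G$ act on a finite-dimensional space $E$ that is a
direct sum of irreducible representations. If $T:E\to E$ is linear and
$\E_{g\in\mathcal G}\rk[g,T]\le r$, then some $T_0$ commuting with $\mathcal G$
satisfies $\rk(T-T_0)\le2r$.
\end{lemma}
\begin{proof}
For subspaces of $E\oplus E$ put $\delta(U',U'')=\dim U'+\dim U''-2\dim(U'\cap U'')$.
Let $U$ be the graph of $T$, so that $\delta(U,gU)=2\rk[g,T]$. The function
$\Phi(U')=\E_g\delta(U',gU)$ is submodular, because
\[
 \dim((U'+U'')\cap gU)+\dim(U'\cap U''\cap gU)\ge\dim(U'\cap gU)+\dim(U''\cap gU).
\]
So its minimizers are closed under intersection. The smallest minimizer $U_0$ is
$\mathcal G$-invariant, and hence $\delta(U_0,U)=\Phi(U_0)\le\Phi(U)\le2r$.

Let $U_1$ be an invariant complement of $U_0\cap(0\oplus E)$ in $U_0$. It is the
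graph of an equivariant map on a subrepresentation. Extend that map by zero on an
invariant complement to obtain $T_0$. Since $U\cap(0\oplus E)=0$, the codimension of
$U_1$ in $U_0$ is at most $\dim U_0-\dim(U_0\cap U)$. Therefore
$\dim(U_1\cap U)\ge\dim U-\delta(U_0,U)$, which gives the claim.
\end{proof}

\subsection*{Step 2: a rank-metric code with few checks}

Put $N=100\nu$ and $d=1600$.

\begin{lemma}\label{lem:sketch}
For large $\nu$ there are matrices $P_0,\dots,P_d,Q_0,\dots,Q_d\in\F_2^{\nu\times N}$
such that:
\begin{enumerate}[label=(\roman*)]
\item the map $T\mapsto(P_iTQ_i^{\mathsf T})_{0\le i\le d}$ on $N\times N$ matrices
 is onto;
\item every subspace $U\subseteq\F_2^N$ with $\dim U\le\nu/2$ satisfies
 $\frac1d\sum_{i=1}^d\dim(U\cap\ker P_i)\le\frac14\dim U$, and likewise for the
 $Q_i$.
\end{enumerate}
They can be found by exhaustive search in time $2^{O(\nu^2)}$.
\end{lemma}
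\begin{proof}
Choose the matrices uniformly and independently. If (i) fails, then
$\sum_iP_i^{\mathsf T}\Theta_iQ_i=0$ for a nonzero tuple of $\nu\times\nu$ matrices
$\Theta_i$. Fix a tuple, and put $r=\sum_i\rk\Theta_i$ and $r'=\min\{r,N\}$. The sum
is distributed as $AB$, for independent uniform $A\in\F_2^{N\times r}$ and
$B\in\F_2^{r\times N}$.

If $\rk B\le r'/2$, then at least half of the first $r'$ rows of $B$ lie in the span
of the earlier rows, and that span has dimension at most $N/2$. This has probability
at most $2^{r'-Nr'/4}$. Otherwise $AB=0$ has probability at most $2^{-Nr'/2}$. For
$r\le N$ there are at most $((d+1)4^\nu)^r$ tuples. Altogether there are
$2^{1601\nu^2}$ tuples, while $N^2/4=2500\nu^2$. A union bound shows that (i) fails
with probability $o(1)$.

For (ii), fix $U$ of dimension $u$ with $1\le u\le\nu/2$. Then
$\Pr[\dim(U\cap\ker P_i)\ge v]\le2^{uv-\nu v}\le2^{-\nu v/2}$. So the $d$ dimensions
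sum to more than $400u$ with probability at most $(u+1)^d2^{-2Nu}$. There are at most
$2^{Nu}$ such subspaces. Summing over $u$ gives $o(1)$.
\end{proof}

\subsection*{Step 3: a gap in the possible ranks}

Order $\Omega=\{0,\dots,p-1\}^2$ lexicographically, with the first coordinate most
significant. Note that $|\Omega|=s$. Let $\Psi$ consist of the partial maps
\[
 (x,y)\mapsto(\psi_i(x),y),\qquad
 \chi:(x,y)\mapsto(x,x+y)\quad\text{for }x+y<p,
\]
and their inverses, where the $\psi_i$ come from (R4). All of them are strictly
increasing.

These maps define an expander on $\Omega$. To see this, let $I\subseteq\Omega$ have
$\partial$ boundary edges. For each fixed $y$, replace the indicator of $I$ by its
majority value over $x$. By (R4) this changes $O(\partial)$ points. The result is a
set $\{0,\dots,p-1\}\times J$. Each pair $y<y'$ is joined by the $\chi$-edge with
$x=y'-y$, so $|J|(p-|J|)=O(\partial)$. It follows that
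$\min\{|I|,s-|I|\}=O(\partial)$. Integrating over level sets gives, for every
$u:\Omega\to\mathbb R$ with mean $\bar u$,
\begin{equation}\label{eq:poincare}
 \sum_\omega|u(\omega)-\bar u|
 \le\frac1s\sum_{\omega,\omega'}|u(\omega)-u(\omega')|
 \le O(1)\sum_{\psi\in\Psi}\ \sum_{\omega\in\operatorname{dom}\psi}
 \bigl(u(\omega)-u(\psi\omega)\bigr)_+ .
\end{equation}

Let $\mathbf E=\F_2^\Omega\otimes\F_2^N$, the space of functions $\Omega\to\F_2^N$.
It has dimension $100\lambda$. A partial injection $\psi$ acts on it by moving the
value at $\omega$ to $\psi(\omega)$ and putting zero elsewhere. Its inverse acts as
the transpose. For a matrix $\mathbf A$ on $\mathbf E$, put
\[
 \Sigma_i(\mathbf A)=(I_s\otimes P_i)\,\mathbf A\,(I_s\otimes Q_i)^{\mathsf T}.
\]

\begin{lemma}[Rank gap]\label{lem:gap}
There is an absolute constant $\kappa_3$ with the following property. Suppose that
$\rk[\psi,\mathbf A]\le r$ for all $\psi\in\Psi$, and $\rk\Sigma_i(\mathbf A)\le r$
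for $1\le i\le d$. Then
\[
 \boxed{\rk\mathbf A\le\kappa_3r\qquad\text{or}\qquad\rk\mathbf A>\lambda/4.}
\]
\end{lemma}
\begin{proof}
Assume $\rk\mathbf A\le\lambda/4$, and let $U$ be the image of $\mathbf A$. Then
$\dim(U+\psi U)\le\dim U+r$ for all $\psi\in\Psi$. For $\omega\in\Omega$ let
\[
 U_\omega=\{v(\omega):v\in U,\ v(\omega')=0\text{ for all }\omega'>\omega\},
 \qquad u(\omega)=\dim U_\omega .
\]
Then $\sum_\omega u(\omega)=\dim U$, so $\bar u\le\nu/4$. Since $\psi$ is
increasing, $U_\omega\subseteq(U+\psi U)_{\psi(\omega)}$ for $\omega$ in its domain.
Hence $\sum_\omega(u(\omega)-u(\psi\omega))_+\le r$. If $u(\omega)>\nu/2$, then
$u(\omega)\le2(u(\omega)-\bar u)$. By \eqref{eq:poincare}, these large values sum to
$O(r)$.

Apply Lemma~\ref{lem:sketch}(ii) to the remaining $U_\omega$. This gives
\[
 \frac1d\sum_{i=1}^d\dim\bigl(U\cap\ker(I_s\otimes P_i)\bigr)
 \le\frac1d\sum_{i=1}^d\sum_\omega\dim(U_\omega\cap\ker P_i)
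 \le\tfrac14\rk\mathbf A+O(r).
\]
The family $\Psi$ is closed under transposition. So the same bound holds for the
image $U'$ of $\mathbf A^{\mathsf T}$ and the $Q_i$. By Sylvester's rank inequality,
\[
 \rk\Sigma_i(\mathbf A)\ge\rk\mathbf A-\dim\bigl(U\cap\ker(I_s\otimes P_i)\bigr)
 -\dim\bigl(U'\cap\ker(I_s\otimes Q_i)\bigr).
\]
Averaging over $i$ gives $r\ge\frac12\rk\mathbf A-O(r)$.
\end{proof}

\subsection*{Step 4: from one permutation to all its powers}

\begin{lemma}\label{lem:powers}
Let $\eta$ be sufficiently small, $p\ge2/\eta$ and $r=\eta\lambda$. Let $g$ permute
$\Omega$ in $p$ cycles of length $p$. There is a set $\Psi_g$ of $O(1/\eta)$ partial
injections of $\Omega$ with the following property. If $\rk[\psi,\bM]\le r$ for all
$\psi\in\Psi_g$, and $\rk\Sigma_i(\bM)\le r$ for $1\le i\le d$, then
$\rk[g^u,\bM]=O(r)$ for every $u$.
\end{lemma}
\begin{proof}
Relabelling $\Omega$ preserves the ranks of the $\Sigma_i$. We may therefore assume
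$g(x,y)=(x,y+1\bmod p)$. Put $v=\lfloor\eta p\rfloor$ and
\[
 \Psi_g=\Psi\cup\{g\}\cup\{g^{iv}:0\le i\le p/v\}.
\]
For $0\le u\le v$ let $\mathbf A_u=g^u\bM g^{-u}-\bM$. Then
$\rk\Sigma_i(\mathbf A_u)\le2r$.

The permutation $g$ commutes with each map $(x,y)\mapsto(\psi_i(x),y)$ and with its
inverse. The partial maps $\chi g^u$ and $g^u\chi$ can differ only where $y\ge p-u$
or $p-u\le x+y<p$. There are at most $2up$ such points. So $g^{-u}\chi g^u-\chi$ has
rank at most $2upN\le200r$ on $\mathbf E$. By transposition the same holds for
$\chi^{-1}$. Consequently, for all $\psi\in\Psi$,
\[
 \rk[\psi,\mathbf A_u]\le\rk[g^{-u}\psi g^u,\bM]+\rk[\psi,\bM]\le402r .
\]

By Lemma~\ref{lem:gap}, each $\mathbf A_u$ has rank at most $402\kappa_3r$ or above
$\lambda/4$. Now $\mathbf A_0=0$ and $\mathbf A_{u+1}=g\mathbf A_ug^{-1}+\mathbf A_1$,
so the rank grows by at most $r$ at each step. If $(402\kappa_3+1)\eta\le\frac14$, it
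cannot cross the gap. Thus $\rk[g^u,\bM]=O(r)$ for $u\le v$. Every power of $g$ is
$g^{iv}g^u$ with $i\le p/v$ and $u\le v$, and the rank of a commutator with $\bM$ is
subadditive under products.
\end{proof}

\subsection*{Step 5: equal copies and scalars}

\begin{proof}[Proof of Proposition~\ref{prop:copies}]
Identify $\Omega$ with $\F_p^2$. Let $g_1,\dots,g_4$ send $(x,y)$ to
\[
 (x+1,y),\qquad(x,y+1),\qquad(x+1,y+x),\qquad(x+y,y+1).
\]
Since $p$ is an odd prime, each has order $p$ and no fixed point. Let $\Lambda$ be
the block diagonal map on $V^s$ that multiplies the $i$th block by $\zeta^i$. Put
$\bM^\flat=\Sigma_0(\bM)$. The tests are
\[
 [\psi,\bM]=0\ \ \bigl(\psi\in\Psi_{g_1}\cup\dots\cup\Psi_{g_4}\bigr),\qquad
 \Sigma_i(\bM)=0\ \ (1\le i\le d),\qquad[\Lambda,\bM^\flat]=0 .
\]

For (a), Lemma~\ref{lem:sketch}(i) gives $T$ with $P_0TQ_0^{\mathsf T}=M$ and
$P_iTQ_i^{\mathsf T}=0$ for $i\ge1$. Take $\bM=I_s\otimes T$.

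For (b), let $r=\eta\lambda$ and $\mathcal G=\F_p^2\rtimes\mathrm{SL}_2(\F_p)$. Every
matrix in $\mathrm{SL}_2(\F_p)$ is a product of at most four elementary matrices.
These are the linear parts of the powers of $g_3$ and $g_4$. So every
$g\in\mathcal G$ is a product of at most six powers of the $g_i$, and
Lemma~\ref{lem:powers} gives $\rk[g,\bM]=O(r)$.

Since $s$ is odd, $\F_2^\Omega$ is the direct sum of the constants and the functions
of sum zero. The second summand is irreducible. Indeed, over the algebraic closure it
is the sum of the distinct nontrivial characters of the translation group, and
$\mathrm{SL}_2(\F_p)$ permutes these transitively. Thus Lemma~\ref{lem:round} applies
to $\mathbf E$. It gives a matrix that commutes with $\mathcal G$ and is within rank
$O(r)$ of $\bM$. The action on $\Omega$ is doubly transitive, so this matrix is
$I_s\otimes T+J\otimes T'$, where $J$ is the all-ones matrix. The second term has
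rank at most $N=100\lambda/s$, which is $O(r)$ for large $\mu$. With
$M_1=P_0TQ_0^{\mathsf T}$ we obtain
\[
 \rk(\bM^\flat-I_s\otimes M_1)=O(r).
\]

The last test now gives $\sum_{i=1}^s\rk[\zeta^i,M_1]=O(r)$. Since $s\ge3\mu$, each
element of $\langle\zeta\rangle$ occurs at least $s/(6\mu)$ times in this sum. So the
average of $\rk[z,M_1]$ over $z\in\langle\zeta\rangle$ is $O(r/s)$. This group has odd
order, so Lemma~\ref{lem:round} applies by Maschke's theorem. It gives a map $M$ that
commutes with $\zeta$ and satisfies $\rk(M-M_1)=O(r/s)$. Since $K=\F_2(\zeta)$, the map
$M$ is $K$-linear. Finally, $\rk(\bM^\flat-I_s\otimes M)=O(r)$.
\end{proof}

\section*{AI methodology}
An AI system developed the arguments and wrote the text. The proofs have not been
formally verified.

\end{document}
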